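\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\epsilon}
\newcommand{\me}{\mathcal{E}}
\newcommand{\mf}{\mathcal{F}}
\newcommand{\mg}{\mathcal{G}}
\newcommand{\mt}{\mathcal{T}}
\newcommand{\mx}{\mathcal{X}}
\newcommand{\mb}{\mathcal{B}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[The Parisi ansatz at zero temperature]{The Parisi ansatz at zero temperature and the extremal process of the Sherrington--Kirkpatrick model}
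\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Spin glass, ground state, extremal process, ultrametricity, Ruelle cascade, disorder chaos}
\subjclass[2020]{60K35, 82B44, 60G70, 60G15}

\begin{abstract}
The Parisi ansatz predicts that the states of the Sherrington--Kirkpatrick model lying within $O(1)$ of the ground state energy form a random tree with Poisson statistics. We prove this for the unperturbed model in zero field. Group these states into clusters at overlap $q$. Seen from the top, the best energies of the clusters converge to a Poisson process of intensity $e^{-\gamma(q)x}dx$, where $\gamma$ is the zero temperature Parisi order parameter. The overlaps between clusters converge to an independent, time-changed Bolthausen--Sznitman coalescent. The proof rests on an explicit formula for the matrix elements of every polynomial of the coupling matrix between near-ground states. As applications, we obtain the optimal form of the multiple valley property, and show that the ground state becomes chaotic exactly at noise level $1/N$.
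\end{abstract}

\maketitle

\section{The Parisi ansatz}
Let $\Sigma_N:=\{-N^{-1/2},N^{-1/2}\}^N$. We call its elements {\it states}. The {\it overlap} of two states $\sigma$ and $\tau$ is the inner product $\sigma\cdot\tau\in[-1,1]$. Let $J$ be a GOE matrix, that is, a symmetric $N\times N$ matrix with independent centered Gaussian entries, of variance $1/N$ above the diagonal and $2/N$ on it. The Hamiltonian of the Sherrington--Kirkpatrick (S-K) model and its maximum are
\[
H_J(\sigma):=\frac N2\,\sigma\cdot J\sigma,\qquad M_J:=\max_{\sigma\in\Sigma_N}H_J(\sigma).
\]
This is the usual normalization, since the diagonal of $J$ only adds a constant to $H_J$. A maximizer is called a {\it ground state}. Almost surely, two states have the same energy only if they are equal or opposite.

The Parisi ansatz \cite{mpv} makes three assertions about the states that matter in equilibrium: their overlaps are ultrametric, they split into a hierarchy of clusters, and the energies of the clusters form a Poisson cascade in the sense of Ruelle \cite{ruelle}. At positive temperature these are now theorems. Panchenko \cite{pan13} derived ultrametricity from the Ghirlanda--Guerra identities \cite{gg}, and Jagannath \cite{jag} constructed the clusters at finite $N$ from the same identities. Chatterjee and Sloman \cite{cs} showed that a hierarchical clustering exists whenever the average Gromov hyperbolicity is small, and they singled out the absolute overlap of the S-K model as a case where this hypothesis was still unproved. Yim \cite{yim} has made their theorem quantitative. For the S-K model itself, Aronow and Lopatto \cite{al} recently identified the limiting overlap array at each fixed positive temperature.

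These results do not describe the top of the energy landscape. A Gibbs sample at fixed temperature lies a distance of order $N$ below $M_J$, while the Gibbs measure at zero temperature sits on two points. At zero temperature the ansatz is instead a statement about the {\it extremal process}, meaning the states with energy $M_J-O(1)$. It predicts that this window contains macroscopically different states, with an explicit joint law for their energy gaps and overlaps. Franz and Parisi \cite{fp} worked out the law of the low-lying excitations from the ansatz, and the presence of such excitations is a standard test for replica symmetry breaking \cite{mprrz}.

Extremal processes have been identified for the generalized random energy model \cite{bk}, where the tree is part of the definition, and for the critical points of pure spherical models \cite{sz}, where the tree has one level. For the S-K model, it is known that there are many nearly orthogonal states within $o(N)$ of the maximum \cite{chatterjee, chl}. As far as we know, it was open whether the $O(1)$ window contains, with probability bounded away from zero, even one state at macroscopic distance from the two ground states. This paper determines the limit of the extremal process at every level of the hierarchy.

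\section{Main result}
The limit is expressed through the zero temperature Parisi formula. For a nonnegative, nondecreasing, right-continuous and integrable function $\gamma$ on $[0,1)$, let $\Phi_\gamma$ solve
\[
\partial_s\Phi+\tfrac12\bigl(\Phi_{xx}+\gamma(s)\Phi_x^2\bigr)=0,\qquad \Phi(1,x)=|x|.
\]
The solution is given by the Cole--Hopf transform for step functions, and it depends continuously on $\gamma\in L^1$. Auffinger and Chen \cite{ac} proved that
\begin{equation}\label{parisi}
E_*:=\lim_{N\to\infty}\frac{\E M_J}{N}=\min_\gamma\biggl(\Phi_\gamma(0,0)-\frac12\int_0^1s\gamma(s)\,ds\biggr),
\end{equation}
and the minimizer is unique \cite[Theorem 4]{chl}. From now on $\gamma$ denotes this minimizer. We use one recent fact about it, from the preprint \cite[Theorem 1.3]{hbchen}; full support is also proved in \cite{oai}.

\begin{thm}[\cite{hbchen}]\label{frsb}
The function $\gamma$ is continuous and strictly increasing on $[0,1)$, and $\gamma(0)=0$.
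\end{thm}

Flipping a few spins can cost very little energy, so it is natural to record only the best state in each valley.

\begin{defn}
Fix $q\in(0,1)$. Let $\sigma^1$ be a ground state. Given $\sigma^1,\ldots,\sigma^n$, let $\sigma^{n+1}$ maximize $H_J$ among the states $\rho$ with $|\rho\cdot\sigma^i|\le q$ for all $i\le n$. We call $\sigma^1,\sigma^2,\ldots$ the leaders at level $q$, and $\Delta_n:=H_J(\sigma^n)-H_J(\sigma^{n+1})$ the gaps.
\end{defn}

The leaders are almost surely unique up to sign, and for each $n$ the first $n$ of them exist when $N$ is large.

Recall that the Bolthausen--Sznitman coalescent \cite{bs} is the Markov process of partitions of $\{1,2,\ldots\}$, started from singletons, such that whenever its restriction to a finite set has $m$ blocks, any given $k\ge2$ of them merge at rate $(k-2)!\,(m-k)!/(m-1)!$. Let $T_{ij}$ be the first time at which $i$ and $j$ share a block. Let $\xi_1,\xi_2,\ldots$ be i.i.d.~exponential variables of mean one, independent of the coalescent.

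\begin{thm}\label{main}
For every $q\in(0,1)$, the gaps and overlaps of the leaders at level $q$ satisfy
\[
\Bigl((\Delta_n)_{n\ge1},\ (|\sigma^i\cdot\sigma^j|)_{i\ne j}\Bigr)\longrightarrow
\biggl(\Bigl(\frac{\xi_n}{n\gamma(q)}\Bigr)_{n\ge1},\ \Bigl(\gamma^{-1}\bigl(\gamma(q)e^{-T_{ij}}\bigr)\Bigr)_{i\ne j}\biggr)
\]
as $N\to\infty$, in the sense of finite dimensional distributions.
\end{thm}

The variables $\xi_n/(n\gamma(q))$ are the successive spacings of a Poisson process of intensity $e^{-\gamma(q)x}dx$. With the independent coalescent, this is the description in \cite{bs} of Ruelle's cascade, here seen from its highest point. The simplest case of the theorem gives the order parameter a direct meaning: for $w\ge 0$,
\[
\lim_{N\to\infty}\P\Bigl(M_J-\max_{|\rho\cdot\sigma^1|\le q}H_J(\rho)>w\Bigr)=e^{-\gamma(q)w}.
\]
The next corollary shows that the leaders represent true clusters. Unlike the clustering in \cite{cs}, this one has no exceptional set.

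\begin{cor}\label{clusters}
Fix $q\in(0,1)$ and $w>0$. With probability tending to one, the relation $|\sigma\cdot\tau|>q$ is an equivalence relation on $\{H_J\ge M_J-w\}$. The number of classes converges in law to a geometric random variable on $\{1,2,\ldots\}$ with mean $e^{\gamma(q)w}$.
\end{cor}

The difficulty is that the S-K Hamiltonian is quadratic. Adding a multiple of $\sigma\sigma^T$ to $J$ changes the energy of $\rho$ by a multiple of $(\sigma\cdot\rho)^2$, and one function of the overlap cannot determine the law. We show that if $\sigma$ and $\rho$ are near-ground states and $p$ is a polynomial, then $\rho\cdot p(J)\sigma$ is close to an explicit function of $\sigma\cdot\rho$ (Theorem \ref{spectral}). These functions are dense in the odd functions. Hence rank one changes of $J$ can move the energies of chosen branches of the tree by chosen amounts, and the cost of such a change can be read off from the Gaussian density. The argument treats Gaussian couplings in zero field. It gives no rate of convergence, and it says nothing about the fluctuations of $M_J$ itself.

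\section{Multiple valleys and disorder chaos}
Chatterjee \cite{chatterjee} found a growing number of nearly orthogonal states with energy at least $(1-\delta_N)M_J$, where $\delta_N=(\log N)^{-1/8}$. The first open question in that paper asks for a negative power of $N$, preferably smaller than $N^{-1/2}$. Theorem \ref{main} shows that the exact condition is $N\delta_N\to\infty$.

\begin{thm}\label{valleys}
Let $w_N>0$. The following holds if and only if $w_N\to\infty$. There are $n_N\to\infty$ and $\ep_N\to0$ such that, with probability tending to one, $\{H_J\ge M_J-w_N\}$ contains $n_N$ states whose pairwise overlaps are at most $\ep_N$ in absolute value.
\end{thm}

A related question is how much noise is needed to change the ground state. Let $J'$ be an independent copy of $J$, and let $\sigma(t)$ be a ground state of $e^{-t}J+\sqrt{1-e^{-2t}}\,J'$. Chen, Handschy and Lerman \cite{chl} proved that $\sigma(0)\cdot\sigma(t)\to0$ for fixed $t>0$; see also Eldan \cite{eldan}. We find the threshold.

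\begin{thm}\label{chaos}
If $Nt_N\to0$, then $|\sigma(0)\cdot\sigma(t_N)|\to1$ in probability. If $Nt_N\to\infty$, then $\sigma(0)\cdot\sigma(t_N)\to0$ in probability.
\end{thm}

These two theorems and Corollary \ref{clusters} are proved in Section \ref{appsec}.

\section{Preliminary steps}
``With high probability'' means with probability tending to one as $N\to\infty$, and $o_P(1)$ is a random variable tending to zero in probability. We write $\|\cdot\|$ for Euclidean and operator norms, and put $\ip AB:=\tr(A^TB)$ and $|A|^2:=\ip AA$ for matrices. We freely use that $\|J\|\le3$ with high probability, that $M_J/N\to E_*$ in probability, and that $\frac N2\ip JA$ has variance $\frac N2|A|^2$ for symmetric $A$. The set of near-ground states is
\[
A_J(\delta):=\{\sigma\in\Sigma_N: H_J(\sigma)\ge M_J-\delta N\}.
\]
Counting the sites where $\sigma$ and $\tau$ differ shows that any three states satisfy
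\begin{equation}\label{hamming}
|\rho\cdot(\sigma-\tau)|\le1-\sigma\cdot\tau=\tfrac12\|\sigma-\tau\|^2.
\end{equation}
Given $\eta\in(0,1]$, we realize the disorder as
\begin{equation}\label{split}
J=aJ_0+bJ_1,\qquad a:=\sqrt{1-\eta},\quad b:=\sqrt\eta,
\end{equation}
where $J_0$ and $J_1$ are independent GOE matrices. Finally, let
\[
\chi(s):=\int_s^1\gamma(u)\,du.
\]
This function is continuous and strictly decreasing on $[0,1]$, with $\chi(1)=0$.

The first lemma is a consequence of the known optimality conditions for $\gamma$.

\begin{lmm}\label{energy}
We have $E_*=\int_0^1s\gamma(s)\,ds=\frac12\int_0^1(1-s^2)\,d\gamma(s)$ and $\Phi_\gamma(0,0)=\frac32E_*$.
\end{lmm}
\begin{proof}
Write $\Phi=\Phi_\gamma$. We use the following facts, for which see \cite[Propositions 2 and 3]{chl} and \cite[Section 3.1]{hbchen}. The function $\Phi$ is continuous, it is convex and $1$-Lipschitz in $x$, and its $x$-derivatives are bounded and continuous on $[0,s]\times\R$ for $s<1$. If $B$ is a Brownian motion, $dX_s=\gamma(s)\Phi_x(s,X_s)ds+dB_s$ and $X_0=0$, then $m_s:=\Phi_x(s,X_s)$ satisfies $\E m_s^2=s$ on the support of $d\gamma$. By Theorem \ref{frsb}, this holds for all $s<1$.

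Let $c_s:=\Phi_{xx}(s,X_s)$. It\^o's formula gives
\[
d\Phi(s,X_s)=\tfrac12\gamma m_s^2\,ds+m_s\,dB_s,\qquad dm_s=c_s\,dB_s,\qquad dc_s=-\gamma c_s^2\,ds+\Phi_{xxx}\,dB_s.
\]
Hence $\E c_s^2=1$, and $\E c_s=\chi(s)+c$ for a constant $c$. The limit $m_1$ has $\E m_1^2=1$, so $m_1=\pm1$, and $m_1X_1=|X_1|$ by convexity. Now $\E|m_1-m_s|=\E(1-m_1m_s)=1-s$. By H\"older's inequality with exponents $3/2$ and $3$,
\[
\int_s^1(\chi(u)+c)\,du=\E[(m_1-m_s)(B_1-B_s)]=O((1-s)^{7/6}).
\]
This forces $c=0$. Put $I:=\int_0^1s\gamma(s)\,ds=\int_0^1\chi(s)\,ds$. Then $\E m_1B_1=I$, so $\E|X_1|=\E m_1X_1=2I$ and $\Phi(0,0)=\E|X_1|-\frac12I=\frac32I$. By \eqref{parisi}, $E_*=I$. The other expression for $E_*$ follows from Fubini's theorem.
\end{proof}

Let $U_k$ be the Chebyshev polynomials orthonormal for the semicircle law, defined by $U_{-1}=0$, $U_0=1$ and $U_{k+1}(z)=zU_k(z)-U_{k-1}(z)$. The next lemma is a matrix form of the Mehler formula of free probability (see \cite{biane}).

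\begin{lmm}\label{mehler}
Fix $\eta\in(0,1)$ and $k,l\ge0$. If $\sigma$ and $\tau$ are unit vectors that are measurable functions of $J$, then
\[
\sigma\cdot U_k(J_0)J_1U_l(J_0)\tau=a^{k+l}b\;\sigma\cdot U_{k+l+1}(J)\tau+o_P(1).
\]
\end{lmm}
\begin{proof}
The matrix $W:=bJ_0-aJ_1$ is a GOE matrix independent of $J$, and $J_0=aJ+bW$, $J_1=bJ-aW$. By the Gaussian Poincar\'e inequality, the conditional variance of the left side given $J$ has mean $O(1/N)$. So it suffices to compute $V_{k,l}:=\E_W[U_k(J_0)J_1U_l(J_0)]$. Let $V_l:=\E_WU_l(J_0)$, and write $\approx$ when the difference of two matrices has norm $o_P(1)$.

For a monomial $P$ in $J$ and $W$, Gaussian integration by parts gives
\[
\E_W[WP]=\frac1N\sum_{P=P'WP''}\E_W\bigl[(\tr P')P''+(P')^TP''\bigr],
\]
and the terms with a transpose are $\approx0$. The derivative of $U_k$ at $J_0$ in a direction $Z$ is $\sum_{i+j=k-1}U_i(J_0)ZU_j(J_0)$. Moreover, $N^{-1}\tr U_i(J_0)\to\one_{\{i=0\}}$ in $L^2$ by Wigner's theorem, and $N^{-1}\tr(U_k(J_0)J_1U_i(J_0))\to0$ in $L^2$ by independence. Therefore
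\[
\E_W[WU_l(J_0)]\approx bV_{l-1},\qquad \E_W[WU_k(J_0)J_1U_l(J_0)]\approx bV_{k-1,l}-a\one_{\{k=0\}}V_l.
\]
The recursion for $U_k$ now yields
\begin{gather*}
V_{l+1}\approx aJV_l-a^2V_{l-1},\qquad V_{0,l}\approx bJV_l-abV_{l-1},\\
V_{k+1,l}\approx aJV_{k,l}-a^2V_{k-1,l}-ab\one_{\{k=0\}}V_l.
\end{gather*}
By induction, $V_l\approx a^lU_l(J)$ and $V_{k,l}\approx a^{k+l}b\,U_{k+l+1}(J)$.
\end{proof}

We also need to know that $J^k\sigma$ is not concentrated on a few sites when $\sigma$ is a near-ground state. For $S\subset\{1,\ldots,N\}$, let $P_S$ be the projection on the coordinates in $S$.

\begin{lmm}\label{deloc}
Let $k\ge0$ and let $\delta_N>0$ tend to zero. The maximum of $\|P_SJ^k\sigma\|$ over $\sigma\in A_J(\delta_N)$ and $|S|\le\delta_NN$ is $o_P(1)$.
\end{lmm}
\begin{proof}
Write $\delta=\delta_N$. We first show that $N^{-1}\log|A_J(\delta)|=o_P(1)$. Let $W$ be an independent GOE matrix. Then
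\[
M_{J+\sqrt\delta W}\ge M_J-\delta N+\sqrt\delta\max_{A_J(\delta)}H_W.
\]
The left side has mean $\sqrt{1+\delta}\,\E M_J$, so $\E\max_{A_J(\delta)}H_W=O(\sqrt\delta N)$. Fix $r>0$, and take a maximal subset of $A_J(\delta)$ with pairwise absolute overlaps at most $1-r$. By Sudakov's minoration, applied given $J$, its size is $e^{o_P(1)N}$. Every state in $A_J(\delta)$ differs in at most $rN/2$ sites from a member of this subset or its negative. Letting $r\to0$ proves the claim.

Let $J^S:=(I-P_S)J(I-P_S)$. If $\|J\|\le3$, then $|H_J-H_{J^S}|\le3\sqrt\delta N$, and hence
\[
A_J(\delta)\subset A_{J^S}(7\sqrt\delta)\subset A_J(13\sqrt\delta).
\]
For fixed $S$ and $\sigma$, put $w_m:=(J^S)^m(I-P_S)\sigma$. Given $J^S$, the vector $P_SJw_m$ has $|S|$ independent centered Gaussian coordinates of variance $\|w_m\|^2/N$. So for fixed $\ep>0$, the conditional probability that $\|P_SJw_m\|>\ep\|w_m\|$ is at most $2^{|S|/2}e^{-\ep^2N/4}$. Take a union bound over $m<k$ and $\sigma\in A_{J^S}(7\sqrt\delta)$, on the $J^S$-measurable event that this set has at most $e^{\ep^2N/8}$ elements, and then over the $e^{o(N)}$ sets $S$. By the first paragraph, applied to $13\sqrt\delta$, the size condition holds for all $S$ with high probability.

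Thus with high probability $\|P_SJw_m\|\le\ep\|w_m\|$ for all $S$, all $\sigma\in A_J(\delta)$ and all $m<k$. Since $Jw_m=w_{m+1}+P_SJw_m$, we get $\|J^k\sigma-w_k\|\le 3^k(\sqrt\delta+k\ep)$. As $P_Sw_k=0$, the lemma follows.
\end{proof}

\section{A perturbed two-replica bound}\label{gtsec}
In this section we prove a variant of the bound of Guerra \cite{guerra} and Talagrand \cite{talagrand} for two coupled copies of the system. The new feature is that a small part of the disorder is replaced by a Gaussian process whose law may depend on the rest of the disorder.

In this section and the next, $q\in[0,1]$ denotes the overlap of a pair. Let $\Omega_q$ be the set of pairs $x=(\sigma^1,\sigma^2)$ of states with $\sigma^1\cdot\sigma^2=q$. At most $N+1$ of these sets are nonempty. Put $H_J(x):=H_J(\sigma^1)+H_J(\sigma^2)$. For a second pair $x'=(\tau^1,\tau^2)$, let $R=R(x,x')$ be the $2\times2$ matrix $(\sigma^i\cdot\tau^j)$. Define
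\[
Q_s:=\begin{pmatrix}s&\min\{s,q\}\\ \min\{s,q\}&s\end{pmatrix},\qquad Q:=Q_1,\qquad
y(s):=\begin{cases}\gamma(s)/2&\text{if }s<q,\\ \gamma(s)&\text{if }s\ge q.\end{cases}
\]
Note that $\frac1{2N}\E(H_J(x)-H_J(x'))^2=\frac12(|Q|^2-|R|^2)$ for $x,x'\in\Omega_q$. We write $\E_0$ for conditional expectation given $J_0$.

\begin{prop}\label{gt}
Fix $L\ge1$, $\eta\in(0,1)$ and $t\in(0,1/2)$. For each $q$, let $D_q$ be a deterministic $L$-Lipschitz function on $[-1,1]^{2\times2}$ with $D_q(Q)=0$, and let $\Omega_q'\subset\Omega_q$ be determined by $J_0$. Suppose that, given $J_0$, $Y$ is a centered Gaussian process on $\bigcup_q\Omega_q'$ with variances at most $LN$, and that for all $x,x'\in\Omega_q'$,
\begin{equation}\label{incr}
\frac{\E_0(Y(x)-Y(x'))^2}{2N}\le\frac{|Q|^2-|R|^2}2+t\min\bigl\{D_q(R)+Lt,\ L\ip Q{Q-R}\bigr\}.
\end{equation}
Then with high probability, for all $q$ and all $x\in\Omega_q'$,
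\[
\frac{aH_{J_0}(x)+bY(x)}N\le2E_*+\eta t\biggl(-\frac12\int_0^1y(s)\,dD_q(Q_s)+C\chi(1-t)\biggr),
\]
where $C$ depends only on $L$.
\end{prop}
\begin{proof}
Fix $q$ and define the Lipschitz functions
\begin{align*}
\omega_0(s)&:=\tfrac12(|Q|^2-|Q_s|^2),\\
\omega(s)&:=(1+2tL)\omega_0(s)-tD_q(Q_s)-14L^2t\min\{t,1-s\}.
\end{align*}
Both vanish at $s=1$. With $d:=|R-Q_s|$, we have
\begin{equation}\label{square}
\tfrac12(|Q|^2-|R|^2)+\omega_0(s)+\tfrac12d^2=|Q|^2-\ip{Q_s}R.
\end{equation}
We claim that for all $s\in[0,1]$ and $x,x'\in\Omega_q'$,
\begin{equation}\label{dominate}
\frac{\E_0(Y(x)-Y(x'))^2}{2N}+\omega(s)\le(1+tL)\bigl(|Q|^2-\ip{Q_s}R\bigr).
\end{equation}
To see this, subtract the right side of \eqref{incr} from the right side of \eqref{dominate}. Using the first term of the minimum, and $|Q_s|\le2$, the difference is at least
\[
(1+2tL)\omega_0(s)-tD_q(Q_s)+\tfrac12d^2-3tLd-Lt^2\ge(1+2tL)\omega_0(s)-tD_q(Q_s)-6L^2t^2.
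\]
Using the second term, it is at least $\omega_0(s)+tL\ip{Q-Q_s}R$. Since $|R|\le2$, $|Q-Q_s|\le2(1-s)$ and $\omega_0(s)\le4(1-s)$, this is at least $(1+2tL)\omega_0(s)-tD_q(Q_s)-14Lt(1-s)$. Together these prove \eqref{dominate}.

Next we introduce a cascade. Take a partition $0=s_0<\cdots<s_r=1$ containing $q$. Let $\bar\gamma$ be the step function whose value on each interval is the value of $\gamma$ at its midpoint. Put $\lambda:=\sqrt{1+\eta tL}$, and let $\bar y$ equal $\bar\gamma/(2\lambda)$ on $[0,q)$ and $\bar\gamma/\lambda$ on $[q,1)$. Its values $\bar y_0<\cdots<\bar y_{r-1}$ are positive. For $\beta>\bar y_{r-1}$, let $(w_\alpha)_{\alpha\in\mathbb N^r}$ be the weights of a Ruelle probability cascade with parameters $\bar y_l/\beta$. Write $\alpha\wedge\alpha'=s_l$ if the common initial segment of $\alpha$ and $\alpha'$ has length $l$.

We recall the basic formula for cascades \cite[Theorem 2.9]{panbook}. Attach independent Gaussian vectors, called marks, to the vertices of depths $1,\ldots,r$, with the same law within each depth. Let $Z_r$ be a Lipschitz function of the marks on a path. Define $Z_l:=\bar y_l^{-1}\log\E e^{\bar y_lZ_{l+1}}$, where the expectation is over the mark at depth $l+1$. Then
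\[
\beta^{-1}\E\log\sum_\alpha w_\alpha e^{\beta Z_r(\alpha)}=Z_0.
\]
The number $Z_0$ is additive over functions of independent families of marks.

We use two kinds of fields, both sums of marks along the path and independent of everything else. First, let $h_\alpha(x):=\sqrt N(h_\alpha^1\cdot\sigma^1+h_\alpha^2\cdot\sigma^2)$, where the $N$ coordinates of $(h^1_\alpha,h^2_\alpha)$ are independent centered $\R^2$-valued fields with covariance $Q_{\alpha\wedge\alpha'}$. Then
\[
\tfrac1{2N}\E(h_\alpha(x)-h_{\alpha'}(x'))^2=|Q|^2-\ip{Q_{\alpha\wedge\alpha'}}R.
\]
Second, for a nonincreasing function $\theta$ with $\theta(1)=0$, let $\Theta^\theta_\alpha$ be a centered field with $\frac1{2N}\E(\Theta_\alpha^\theta-\Theta_{\alpha'}^\theta)^2=\theta(\alpha\wedge\alpha')$. Its value of $Z_0$ is
\[
I(\theta):=-\frac N2\int_0^1\bar y\,d\theta.
\]
We use the same linear formula for $I(\theta)$ when $\theta$ is not monotone. For $\Omega\subset\Omega_q$, let
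\[
\mf_\Omega(Z):=\frac1\beta\,\E_0\log\sum_\alpha\sum_{x\in\Omega}w_\alpha e^{\beta Z(x,\alpha)}.
\]
By Gaussian interpolation, as in the proof of the Sudakov--Fernique inequality, this does not decrease when an independent centered Gaussian summand of $Z$ is replaced by one with larger mean square increments.

Write $\omega=\omega_+-\omega_-$, with $\omega_\pm$ nonincreasing and vanishing at $1$. By \eqref{dominate}, we may replace $Y+\Theta^{\omega_+}$ by $\sqrt{1+tL}\,h+\Theta^{\omega_-}$. Enlarging $\Omega_q'$ to $\Omega_q$ afterwards, we obtain
\[
\E_0\max_{\Omega_q'}(aH_{J_0}+bY)+b^2I(\omega)\le\Gamma_q:=\mf_{\Omega_q}\bigl(aH_{J_0}+b\sqrt{1+tL}\,h\bigr).
\]
Now $J_0$ enters $\Gamma_q$ only through $H_{J_0}$. After averaging over $J_0$, identity \eqref{square} lets us replace $H_{J_0}+\Theta^{\omega_0}$ by an independent copy of $h$. Since $a^2+b^2(1+tL)=\lambda^2$, this gives
\[
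\E\Gamma_q+a^2I(\omega_0)\le\mf_{\Omega_q}(\lambda h)\le2N\bigl(\lambda\Phi_{\bar\gamma}(0,0)+\beta^{-1}\log2\bigr).
\]
For the last inequality, bound $h_\alpha(x)$ by the sum of the absolute values of all coordinates of $h^1_\alpha$ and $h^2_\alpha$, and run the recursion at one site, with the factor $\lambda$ scaled out. After time $q$ the two fields move independently with parameter $\bar\gamma$, which gives $\Phi_{\bar\gamma}(q,x_1)+\Phi_{\bar\gamma}(q,x_2)$. Before time $q$ they coincide and the parameter is $\bar\gamma/2$, which gives $2\Phi_{\bar\gamma}(0,0)$.

Choose the partition fine enough and $\beta$ large enough. Then
\[
\frac1N\E_0\max_{\Omega_q'}(aH_{J_0}+bY)\le\frac{\Gamma_q-\E\Gamma_q}N+2\lambda\Phi_\gamma(0,0)+\frac1{2\lambda}\int_0^1y\,d(a^2\omega_0+b^2\omega)+\eta t^2.
\]
By Lemma \ref{energy}, $2\Phi_\gamma(0,0)=3E_*$ and $\int y\,d\omega_0=-2\int s\gamma\,ds=-2E_*$. The coefficient of $\omega_0$ in $a^2\omega_0+b^2\omega$ is $2\lambda^2-1$. So the two middle terms add up to at most
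\[
\Bigl(\lambda+\frac1\lambda\Bigr)E_*+\frac{\eta t}{2\lambda}\biggl(-\int_0^1y\,dD_q(Q_s)+14L^2\chi(1-t)\biggr).
\]
Replacing $\lambda$ by $1$ changes this by at most $C\eta t^2$, and $t\le\chi(1-t)/\gamma(1/2)$. Finally, by Gaussian concentration, the maximum is within $\eta t^2N$ of its conditional mean, and $\Gamma_q$ is within $\eta t^2N$ of its mean, outside an event whose probability is exponentially small uniformly in $q$. A union bound over $q$ finishes the proof.
\end{proof}

\section{Spectral overlaps of near-ground states}
For $k\ge0$, define an odd $C^1$ function on $[-1,1]$ by
\[
\kappa_k(r):=(k+1)\int_0^r\chi(|s|)^k\,ds.
\]
The following theorem is the main tool of the paper.

\begin{thm}\label{spectral}
For every $k\ge0$ and $\ep>0$ there is $\delta>0$ such that, with high probability,
\[
|\sigma\cdot U_k(J)\tau-\kappa_k(\sigma\cdot\tau)|\le\ep\quad\text{for all }\sigma,\tau\in A_J(\delta).
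\]
\end{thm}

The functions $\kappa_k$ are generated by a product, which is a zero temperature form of the multiplication of Parisi matrices \cite{mpv}. For odd $C^1$ functions $\varphi$ and $\psi$, let $\varphi\star\psi$ be the odd function whose derivative on $[0,1]$ is
\begin{equation}\label{star1}
(\varphi\star\psi)'(q)=\varphi'(q)\int_q^1\gamma\psi'\,ds+\psi'(q)\int_q^1\gamma\varphi'\,ds.
\end{equation}
Equivalently, as one checks by differentiation,
\begin{equation}\label{star2}
(\varphi\star\psi)(q)=\int_0^q\gamma\,(\varphi\psi)'\,ds+\int_q^1\gamma(s)\bigl(\varphi'(s)\psi(q)+\varphi(q)\psi'(s)\bigr)\,ds.
\end{equation}
This product is bilinear and continuous in the $C^1$ norm. Since $\int_q^1\gamma\kappa_k'\,ds=\chi(q)^{k+1}$,
\begin{equation}\label{star3}
\kappa_k\star\kappa_l=\kappa_{k+l+1}.
\end{equation}

We prove the theorem by induction. By Lemma \ref{mehler}, the quantity $\sigma\cdot U_{k+1}(J)\tau$ can be recovered from $\sigma\cdot U_k(J_0)J_1\tau$. Given $J_0$ this is a Gaussian process, and the case $k$ tells us its covariance with the Hamiltonian. We add a small multiple of it to the energy of the pair, with either sign, and apply Proposition \ref{gt}. The principle of perturbing a sharp coupled bound in order to determine a statistic is also used in \cite{al}, where the statistics are products of spins.

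\begin{proof}[Proof of Theorem \ref{spectral}]
The case $k=0$ is trivial. Assume the case $k$, and take a small $t>0$. Let $\delta_0$ be given by the case $k$ with error $t$. Choose $\eta$ with $7b\le\delta_0$ and $1-a^k\le t$, and put $\delta:=\eta t^2$. With high probability $\|J-J_0\|\le6b$, and then $A_J(\delta)\subset A_{J_0}(\delta_0)$.

If $\|J_0\|\le3$ and $J_0$ satisfies the conclusion of the case $k$, let $\Omega_q'$ consist of the pairs in $\Omega_q$ with both members in $A_{J_0}(\delta_0)$. Otherwise let $\Omega_q'$ be empty. With $U:=U_k(J_0)$, define
\[
B_x:=\sigma^1(\sigma^1)^T+\sigma^2(\sigma^2)^T,\qquad C_x:=\sigma^1(\sigma^2)^T+\sigma^2(\sigma^1)^T,\qquad F_x:=\tfrac12(UC_x+C_xU),
\]
and $Y(x):=\frac N2\ip{J_1}{B_x\pm tF_x}$. For $x,x'\in\Omega_q'$,
\begin{equation}\label{yincr}
\frac{\E_0(Y(x)-Y(x'))^2}{2N}=\frac{|Q|^2-|R|^2}2+t\Bigl(\pm\frac12\ip{B_x-B_{x'}}{F_x-F_{x'}}+\frac t4|F_x-F_{x'}|^2\Bigr).
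\end{equation}
We bound the last bracket in two ways, with constants depending only on $k$. First, the case $k$ gives
\[
\ip{F_x}{B_{x'}}=f(R)+O(t),\qquad f(R):=\sum_{j=1}^2\bigl(\kappa_k(R_{1j})R_{2j}+\kappa_k(R_{2j})R_{1j}\bigr).
\]
So the bracket is $D_q(R)+O(t)$, where $D_q(R):=\pm\bigl(f(Q)-\frac12f(R)-\frac12f(R^T)\bigr)$. This function is Lipschitz and vanishes at $Q$.

Second, let $\sigma^\pm:=(\sigma^1\pm\sigma^2)/2$ and $\tau^\pm:=(\tau^1\pm\tau^2)/2$, which have squared norms $(1\pm q)/2$. Then
\begin{gather*}
\ip Q{Q-R}=(1+q)\|\sigma^+-\tau^+\|^2+(1-q)\|\sigma^--\tau^-\|^2,\\
|\sigma^\pm(\sigma^\pm)^T-\tau^\pm(\tau^\pm)^T|^2\le2(1\pm q)\|\sigma^\pm-\tau^\pm\|^2.
\end{gather*}
The matrices $B_x$ and $C_x$ are twice the sum and twice the difference of $\sigma^+(\sigma^+)^T$ and $\sigma^-(\sigma^-)^T$, and $|F_x-F_{x'}|\le\|U\|\,|C_x-C_{x'}|$. Hence the bracket is also $O(\ip Q{Q-R})$, uniformly in $q$.

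Thus Proposition \ref{gt} applies, with $L$ depending only on $k$. We have $f(Q_s)=4s\kappa_k(s)$ for $s\le q$, and $f(Q_s)=2q\kappa_k(s)+2s\kappa_k(q)$ for $s\ge q$. By \eqref{star2} and \eqref{star3},
\[
-\frac12\int_0^1y\,dD_q(Q_s)=\pm(\kappa_k\star\kappa_0)(q)=\pm\kappa_{k+1}(q).
\]
So with high probability, for both signs, all $q$ and all $x\in\Omega_q'$,
\[
\frac{H_J(x)}N\pm\frac{bt}2\ip{J_1}{F_x}\le2E_*+\eta t\bigl(\pm\kappa_{k+1}(q)+C\chi(1-t)\bigr).
\]
With high probability, every pair $x$ from $A_J(\delta)$ with overlap $q\ge0$ lies in $\Omega_q'$ and has $H_J(x)\ge N(2E_*-3\delta)$. For all these pairs,
\[
\Bigl|\frac{\ip{J_1}{F_x}}{2b}-\kappa_{k+1}(q)\Bigr|\le3t+C\chi(1-t).
\]
Now let $x$ be a pair from $A_J(\delta)$ that maximizes $|\sigma^1\cdot U_{k+1}(J)\sigma^2-\kappa_{k+1}(\sigma^1\cdot\sigma^2)|$, chosen as a measurable function of $J$. Changing a sign, we can assume that its overlap is nonnegative. By Lemma \ref{mehler}, $\ip{J_1}{F_x}/(2b)=a^k\sigma^1\cdot U_{k+1}(J)\sigma^2+o_P(1)$. So the maximum is at most $C'(t+\chi(1-t))+o_P(1)$, with $C'$ depending only on $k$. Taking $t$ small proves the case $k+1$.
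\end{proof}

For nearby states we need an error that is small compared with their distance.

\begin{cor}\label{relative}
Let $k\ge0$ and $\delta_N\to0$. Uniformly over $\sigma,\tau,\rho\in A_J(\delta_N)$,
\[
\bigl|\sigma\cdot U_k(J)(\rho-\tau)-\bigl(\kappa_k(\sigma\cdot\rho)-\kappa_k(\sigma\cdot\tau)\bigr)\bigr|\le o_P(1)\|\rho-\tau\|.
\]
\end{cor}
\begin{proof}
Choose $r_N\to0$ so slowly that the largest error in Theorem \ref{spectral} over $A_J(\delta_N)$ is $r_N\,o_P(1)$. This covers the case $\|\rho-\tau\|\ge r_N$. In the other case $\rho-\tau$ is supported on at most $r_N^2N$ sites. Then the first term is $o_P(1)\|\rho-\tau\|$ by Lemma \ref{deloc}, and the second is $O(\|\rho-\tau\|^2)$ by \eqref{hamming}.
\end{proof}

\section{Shifting the disorder}
Replacing $J$ by $J+2K/N$ adds $\rho\cdot K\rho$ to the energy of each state $\rho$. The first lemma of this section, an instance of the Cameron--Martin formula, gives the cost of doing so. It plays the part that the Ghirlanda--Guerra identities and Panchenko's invariance principle \cite{gg, pan13} play at positive temperature.

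\begin{lmm}\label{shift}
Let $\eta=\eta_N\in(0,1]$. Let $(\me_x)$ and $(\me_x')$ be two finite families, each consisting of disjoint Borel sets of symmetric matrices. Let $K_x$ be symmetric matrices determined by $J_0$, with a deterministic bound $\max_x|K_x|^2=o(\eta N)$. Suppose that on an event $\mg$, the condition $J\in\me_x$ implies
\[
J+2K_x/N\in\me_x'\quad\text{and}\quad\ip{J_1}{K_x}/b\le\Lambda,
\]
where $\Lambda$ is deterministic. Then
\[
\P\Bigl(J\in\bigcup_x\me_x'\Bigr)\ge e^{-\Lambda-o(1)}\,\P\Bigl(\mg\cap\Bigl\{J\in\bigcup_x\me_x\Bigr\}\Bigr).
\]
\end{lmm}
\begin{proof}
Given $J_0$, the density of $J_1$ is proportional to $e^{-N|J_1|^2/4}$. Translating $J_1$ by $2K_x/(bN)$ gives
\[
\P(J\in\me_x')=\E\biggl[\one_{\{J+2K_x/N\in\me_x'\}}\exp\biggl(-\frac{\ip{J_1}{K_x}}b-\frac{|K_x|^2}{\eta N}\biggr)\biggr].
\]
Restrict the expectation to $\mg\cap\{J\in\me_x\}$ and sum over $x$.
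\end{proof}

The second lemma supplies the shifts. Fix odd $C^1$ functions $\varphi_1,\ldots,\varphi_n$. For a tuple of states $x=(\sigma^1,\ldots,\sigma^n)$, define
\begin{gather*}
\psi_x(\rho):=\sum_{i=1}^n\varphi_i(\sigma^i\cdot\rho),\qquad
\Lambda(x):=-\sum_{i,j=1}^n(\varphi_i\star\varphi_j)(\sigma^i\cdot\sigma^j),\\
d_x(\rho):=\min_{i,\pm}\|\rho\pm\sigma^i\|.
\end{gather*}

\begin{lmm}\label{probe}
Fix $c>0$ and $\delta_N\to0$. Let $\mx$ be a set of $n$-tuples whose Gram matrices have all eigenvalues at least $c$, and such that $\psi_x(\sigma^i)=0$ for all $i$. Let $(\me_x)_{x\in\mx}$ be disjoint Borel sets such that $J\in\me_x$ implies $\sigma^1,\ldots,\sigma^n\in A_J(\delta_N)$. Then for large $N$ there are $\eta=\eta_N\ge1/\log N$, numbers $\ep_N\to0$, and vectors $v_x$ determined by $J_0$, with
\[
\|v_x\|\le\log N\quad\text{and}\quad v_x\cdot\sigma^i=0\ \text{ for all }i,
\]
such that with high probability, $J\in\me_x$ implies
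\begin{enumerate}
\item[(i)] $|v_x\cdot J_1v_x/b+\Lambda(x)|\le\ep_N$ and $|\sigma^1\cdot J_1\sigma^1/b-2E_*|\le\ep_N$, and
\item[(ii)] $|v_x\cdot\rho-\psi_x(\rho)|\le\ep_Nd_x(\rho)$ for all $\rho\in A_J(\delta_N)$.
\end{enumerate}
\end{lmm}
\begin{proof}
Take $\ep>0$. By a diagonal argument, it is enough to achieve errors $O(\ep)$ with a fixed $\eta$ and bounded $\|v_x\|$, where the constant in $O(\ep)$ does not depend on $\ep$. All estimates below hold with high probability, for the tuple $x$ such that $J\in\me_x$. This tuple is a function of $J$.

Since $\chi$ is injective, the polynomials in $\chi$ are dense in $C[0,1]$. So there are finite sums $\sum_kc_{ik}\kappa_k$ within $\ep$ of $\varphi_i$ in the $C^1$ norm. Let $\tilde v_x:=\sum_{i,k}c_{ik}U_k(J_0)\sigma^i$ if $\|J_0\|\le3$, and $\tilde v_x:=0$ otherwise. Choose $\eta$ so small that
\begin{equation}\label{etasmall}
\sum_{i,k}|c_{ik}|\,\|U_k(J_0)-U_k(J)\|\le\ep
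\end{equation}
with high probability. By Theorem \ref{spectral}, $\tilde v_x\cdot\sigma^j=\psi_x(\sigma^j)+O(\ep)=O(\ep)$.

Let $v_x$ be the component of $\tilde v_x$ orthogonal to $\sigma^1,\ldots,\sigma^n$. By the assumption on the Gram matrix, $v_x=\sum_{i,k}\hat c_{ik}U_k(J_0)\sigma^i$, where $\hat c_{i0}=c_{i0}+O(\ep)$ and the other coefficients are unchanged. Thus $\hat\varphi_i:=\sum_k\hat c_{ik}\kappa_k$ is within $O(\ep)$ of $\varphi_i$ in $C^1$. By Lemma \ref{mehler} and Theorem \ref{spectral},
\[
\frac{v_x\cdot J_1v_x}b=\sum_{i,j,k,l}\hat c_{ik}\hat c_{jl}\,a^{k+l}\kappa_{k+l+1}(\sigma^i\cdot\sigma^j)+o_P(1).
\]
If $\eta$ was chosen small enough, dropping the factors $a^{k+l}$ costs at most $\ep$. By \eqref{star3}, the sum then equals $\sum_{i,j}(\hat\varphi_i\star\hat\varphi_j)(\sigma^i\cdot\sigma^j)=-\Lambda(x)+O(\ep)$. Lemma \ref{mehler} also gives $\sigma^1\cdot J_1\sigma^1/b=\sigma^1\cdot J\sigma^1+o_P(1)=2E_*+o_P(1)$. This proves (i).

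For (ii), let $\tau$ be a nearest point to $\rho$ among the $\pm\sigma^j$. Then $v_x\cdot\tau=\psi_x(\tau)=0$. By \eqref{etasmall} and Corollary \ref{relative},
\[
v_x\cdot\rho=v_x\cdot(\rho-\tau)=\sum_i\bigl(\hat\varphi_i(\sigma^i\cdot\rho)-\hat\varphi_i(\sigma^i\cdot\tau)\bigr)+O(\ep)\|\rho-\tau\|.
\]
Replacing $\hat\varphi_i$ by $\varphi_i$ costs a further $O(\ep)\|\rho-\tau\|$, and turns the sum into $\psi_x(\rho)$.
\end{proof}

The matrices $K_x=\pm v_xv_x^T$ satisfy the size condition in Lemma \ref{shift}. They leave the energies of $\pm\sigma^1,\ldots,\pm\sigma^n$ exactly unchanged, and they move all other energies in one direction.

\section{Formation of the tree}
We now show that the near-ground states satisfy Gromov's three point condition with vanishing error. This is the worst-case version of the condition that is averaged in \cite{cs}. The idea is that a violating triple would admit a shift that maps an event into itself and increases its probability.

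\begin{prop}\label{ultra}
Let $\delta_N\to0$ and $\ep>0$. With high probability, every triple of states in $A_J(\delta_N)$, with overlaps $R_{ij}$, satisfies
\[
\min\{R_{12},R_{13}\}\ge\ep\quad\Longrightarrow\quad R_{23}>\min\{R_{12},R_{13}\}-\ep.
\]
\end{prop}
\begin{proof}
Let $G$ belong to the closure of the set of Gram matrices of violating triples of states, over all $N$. By compactness, it suffices to find a neighborhood of $G$ that, with high probability, contains the Gram matrix of no triple from $A_J(\delta_N)$.

We first check that $G$ is nonsingular. By \eqref{hamming}, $1-G_{12}\ge G_{13}-G_{23}\ge\ep$, and similarly $1-G_{13}\ge\ep$ and $1+G_{23}\ge G_{12}+G_{13}\ge2\ep$. So all off-diagonal entries lie in $(-1,1)$. Also, $G=\E\zeta\zeta^T$ for a random vector $\zeta\in\{-1,1\}^3$. Any three distinct vertices of this cube, no two of them opposite, are linearly independent. If $G$ were singular, $\zeta$ would thus take at most two values up to sign. Then some product $\zeta_i\zeta_j$ with $i\ne j$ would be constant, which is impossible.

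Let $m:=\min\{G_{12},G_{13}\}$. Choose a closed interval $I\subset(m-\ep,m)$ of positive length that does not contain $|G_{23}|$, and a nonzero odd $C^1$ function $\varphi$ supported in $I\cup(-I)$. By Theorem \ref{frsb}, $\lambda:=\int_I\varphi^2\,d\gamma>0$. Take $(\varphi_1,\varphi_2,\varphi_3):=(-\varphi,\varphi,\varphi)$, and let $\mx$ be the set of triples with Gram matrix in a small neighborhood of $G$. For $x\in\mx$, no $|R_{ij}|$ lies in $I$, so $\psi_x(\sigma^i)=0$. By \eqref{star2} and integration by parts,
\[
-(\varphi\star\varphi)(R_{ij})=\sgn(R_{ij})\int_0^{|R_{ij}|}\varphi^2\,d\gamma.
\]
This equals $\lambda$ for $R_{12}$, $R_{13}$ and the diagonal entries, and it equals $0$ or $-\lambda$ for $R_{23}$. Therefore $\Lambda(x)\le(3-4)\lambda=-\lambda$.

Let $\me_x$ be the set of $J$ for which $x$ is the first maximizer of $\sum_iH_J(\sigma^i)$ over $\mx$, in some fixed order, and all members of $x$ lie in $A_J(3\delta_N)$. These sets are disjoint, and their union contains every $J$ for which $A_J(\delta_N)$ contains a triple from $\mx$. Let $p$ be the probability of the union. Take $v_x$ from Lemma \ref{probe}. The shift with $K_x=-v_xv_x^T$ maps $\me_x$ into itself. So Lemma \ref{shift} gives $p\ge e^{\lambda-o(1)}(p-o(1))$, and hence $p\to0$.
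\end{proof}

For the rest of the paper we take $\delta_N:=N^{-1/2}$ and write $A:=A_J(\delta_N)$. States outside $A$ lie at least $\sqrt N$ below the maximum. Our shifts change energies by $O(\log^2N)$, so these states never come within $O(1)$ of the top.

\begin{lmm}\label{geometry}
Fix $n$ and $c\in(0,1)$. With high probability the following hold, with $o(1)$ uniform over the states involved.
\begin{enumerate}
\item[(i)] If $n$ states in $A$ have pairwise absolute overlaps at most $1-c$, then all eigenvalues of their Gram matrix are at least $c-o(1)$.
\item[(ii)] If $\rho,\sigma,\tau\in A$, $\rho\cdot\sigma\ge|\rho\cdot\tau|$ and $\sigma\cdot\tau\ge0$, then $\rho\cdot\tau=\min\{\rho\cdot\sigma,\sigma\cdot\tau\}+o(1)$.
\end{enumerate}
\end{lmm}
\begin{proof}
Work on the event of Proposition \ref{ultra}, with $\ep$ tending to zero slowly. By compactness, it is enough to prove the exact statements for a limit $G$ of Gram matrices. Since $A=-A$, the conditions $|G_{ij}|>s$ and $|G_{ik}|>s$, with $s\ge0$, imply $|G_{jk}|>s$ and $G_{ij}G_{ik}G_{jk}>0$. This gives (ii). It also shows that for $s<1$ the matrix $G(s):=(\sgn(G_{ij})\one_{\{|G_{ij}|>s\}})$ is a direct sum of positive semidefinite blocks of rank one. Now (i) follows, because $G=\int_0^1G(s)\,ds$ and $G(s)$ is the identity for $1-c\le s<1$.
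\end{proof}

The functions $\varphi_i$ are odd, so they cannot move states that are orthogonal to all of $x$. The next lemma shows that there are no such states near the top.

\begin{lmm}\label{root}
Let $\sigma^1$ be a ground state. For every $w>0$,
\[
\lim_{\ep\to0}\limsup_{N\to\infty}\P\Bigl(\max_{|\rho\cdot\sigma^1|\le\ep}H_J(\rho)\ge M_J-w\Bigr)=0.
\]
\end{lmm}
\begin{proof}
For a state $\sigma$ with positive first coordinate, let $\me_\sigma$ be the set of $J$ whose only ground states are $\pm\sigma$. Let $\me_\sigma'\subset\me_\sigma$ be the part where the event in the statement fails. Let $\ep<1/2$. Take an odd $C^1$ function $\varphi$ that vanishes on $[0,\ep]$ and near $1$, with $\varphi(s)^2\le2w(1-\ep)(1-s^2)$. Apply Lemma \ref{probe} with $n=1$, and set $K_\sigma:=2w\sigma\sigma^T+v_\sigma v_\sigma^T$.

Relative to $\sigma$, this shift lowers the energy of $\rho$ by $2w(1-(\sigma\cdot\rho)^2)-(v_\sigma\cdot\rho)^2$. Since $d_\sigma(\rho)^2\le2(1-(\sigma\cdot\rho)^2)$, Lemma \ref{probe}(ii) shows that for large $N$ this amount is nonnegative on $A$, and exceeds $w$ if also $|\sigma\cdot\rho|\le\ep$. So with high probability, $J\in\me_\sigma$ implies $J+2K_\sigma/N\in\me_\sigma'$. By \eqref{star2}, $\Lambda(\sigma)=\int_0^1\varphi^2\,d\gamma$. By Lemmas \ref{probe}(i) and \ref{energy},
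\[
\frac{\ip{J_1}{K_\sigma}}b=4wE_*-\Lambda(\sigma)+o(1)=\int_0^1\bigl(2w(1-s^2)-\varphi(s)^2\bigr)\,d\gamma(s)+o(1).
\]
As $d\gamma$ has no atom at $0$, we can choose $\varphi$, depending on $\ep$, so that the integral tends to zero with $\ep$. The result follows from Lemma \ref{shift}.
\end{proof}

\section{Completing the proof of Theorem \ref{main}}
Fix $q\in(0,1)$, and let $G^n:=(|\sigma^i\cdot\sigma^j|)_{i,j\le n}$ for the leaders at level $q$. We prove by induction on $n$ that $(G^n,\Delta_1,\ldots,\Delta_{n-1})$ has the claimed limit. There is nothing to prove for $n=1$, so assume the statement for $n$. Since $T_{ij}$ is exponential, the limiting overlaps have continuous laws on $(0,q)$.

Fix levels $0=q_0<q_1<\cdots<q_r=q$, and put $\gamma_l:=\gamma(q_l)$. Let $\mt$ be a rooted tree with leaves $1,\ldots,n$, all at depth $r$. Let $l(i,j)$ be the depth of the last common ancestor of $i$ and $j$. We say that $G^n$ has {\it shape} $\mt$ if $q_{l(i,j)}<G^n_{ij}<q_{l(i,j)+1}$ for all $i\ne j$. By the induction hypothesis, $G^n$ has some shape with high probability.

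Suppose that the shape is $\mt$. For a state $\rho$, let $s(\rho):=\max_{i\le n}|\rho\cdot\sigma^i|$, and let $i(\rho)$ be the first index attaining the maximum. Call $\rho$ {\it free} if $s(\rho)\le q$. For a free state, let $u(\rho)$ be the ancestor of $i(\rho)$ at the depth $l$ such that $q_l<s(\rho)\le q_{l+1}$, or the root if $s(\rho)=0$. For a vertex $u$ at depth $l<r$ with $c_u$ children, define
\[
X_u:=\min\{H_J(\sigma^n)-H_J(\rho):\rho\text{ is free and }u(\rho)=u\},\qquad\lambda_u:=c_u\gamma_{l+1}-\gamma_l>0,
\]
where $\min\emptyset=\infty$. The next lemma says that the $X_u$ become independent exponential variables.

\begin{lmm}\label{clocks}
Let $\mb\subset[0,\infty)^{n-1}$ be a bounded box. Let $\me$ be the event that $G^n$ has shape $\mt$ and $(\Delta_1,\ldots,\Delta_{n-1})\in\mb$, and let $p:=\lim_N\P(\me)$. For any positive numbers $z_u$,
\[
\lim_{N\to\infty}\P\bigl(\me\cap\{X_u>z_u\text{ for all }u\}\bigr)=p\exp\Bigl(-\sum_u\lambda_uz_u\Bigr).
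\]
\end{lmm}

To prove it, we lower the states attached at $u$ by about $z_u$. This carries $\me$ into the event on the left. Raising them carries that event back into $\me$, provided that no state close to a leader overtakes the leader.

\begin{proof}
Take $\ep>0$ so small that $4\ep<\min_l(q_{l+1}-q_l)$ and $q+\ep<1$. We write $o_\ep(1)$ for a quantity that tends to zero when $N\to\infty$ and then $\ep\to0$.

\smallskip
{\it Step 1: the events.} Let $\mx$ be the set of tuples $x=(\sigma^1,\ldots,\sigma^n)$ such that $\sigma^1$ has positive first coordinate, all eigenvalues of the Gram matrix are at least $(1-q)/2$, and
\[
q_{l(i,j)}+2\ep\le\sigma^i\cdot\sigma^j\le q_{l(i,j)+1}-2\ep\quad\text{for all }i\ne j.
\]
Let $\me_x$ be the set of $J$ for which the first $n$ leaders are unique up to sign, are given by $x$, and have gaps in $\mb$. These are disjoint subsets of $\me$. On $\me$ the first $n$ leaders lie in $A$ for large $N$, and we can choose their signs so that $\sigma^1\cdot\sigma^i\ge0$. The induction hypothesis, Proposition \ref{ultra} and Lemma \ref{geometry}(i) then give $\P(\me\setminus\bigcup_x\me_x)=o_\ep(1)$.

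\smallskip
{\it Step 2: the functions.} Set $z_u:=0$ when $u$ is a leaf. Let $u_l(i)$ be the ancestor of $i$ at depth $l$. Choose $C^1$ functions $\Psi_i$ on $[0,1]$ as follows.
\begin{itemize}
\item On $[0,\ep]$, $\Psi_i$ increases from $0$ to $\sqrt{z_{u_0(i)}}$, in the same way for all $i$.
\item On $[q_l+\ep,q_{l+1}-\ep]$ it equals $\sqrt{z_{u_l(i)}}$, and on $[q+\ep,1]$ it is zero.
\item On $[q_l-\ep,q_l+\ep]$, for $1\le l\le r$, it passes monotonically from one value to the next, in a way that depends only on $u_l(i)$.
\end{itemize}
We make two choices. In the {\it upper} choice, $\Psi_i$ equals the larger of the two values on $[q_l-\ep/2,q_l+\ep/2]$, and in the {\it lower} choice it equals the smaller one.

For $|s-q_l|\le\ep$, let $n_i(s)$ be the number of leaves below $u_l(i)$. Let $\varphi_i$ be the odd function with $\varphi_i'=\Psi_i'/n_i$ on these intervals and $\varphi_i'=0$ on the rest of $[0,1]$. For such $s$ and $x\in\mx$, the indices $j$ with $\sigma^i\cdot\sigma^j>s$ are exactly the leaves below $u_l(i)$. Hence
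\begin{equation}\label{telescope}
\sum_j\one_{\{\sigma^i\cdot\sigma^j>s\}}\varphi_j'(s)=\Psi_i'(s)\quad\text{for all }s\in[0,1].
\end{equation}
Integrating gives $\psi_x(\sigma^i)=\Psi_i(1)=0$, so Lemma \ref{probe} applies. By Lemma \ref{geometry}(ii) and \eqref{telescope}, with high probability all $\rho\in A$ satisfy
\begin{equation}\label{profile}
|\psi_x(\rho)|=\Psi_{i(\rho)}(s(\rho))+o(1)
\end{equation}
when $J\in\me_x$. In the lower choice we also have
\begin{equation}\label{flat}
\psi_x(\rho)=0\quad\text{if $\rho\in A$ is not free.}
\end{equation}
Indeed, let $i=i(\rho)$ and change the sign of $\rho$ so that $\rho\cdot\sigma^i>q$. The function $\varphi_i$ is constant on $[q,1]$. For $j\ne i$ we have $\rho\cdot\sigma^j=\sigma^i\cdot\sigma^j+o(1)$, and $\varphi_j$ is constant within distance $\ep$ of $\sigma^i\cdot\sigma^j$. So $\psi_x(\rho)=\psi_x(\sigma^i)$.

By \eqref{star1}, \eqref{telescope} and Fubini's theorem,
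\[
\Lambda(x)=-2\sum_i\int_0^1\Psi_i'(s)\int_s^1\gamma(t)\varphi_i'(t)\,dt\,ds=-\sum_i\int_0^1\gamma\,\frac{(\Psi_i^2)'}{n_i}\,dt.
\]
In the last sum, the leaves below a vertex $u$ at depth $l\ge1$, with parent $u'$, together contribute $\gamma_l(z_{u'}-z_u)+o_\ep(1)$ from the interval around $q_l$. The interval $[0,\ep]$ contributes $o_\ep(1)$, because $\gamma(0)=0$. So in both choices $\Lambda(x)$ does not depend on $x$, and
\begin{equation}\label{cost}
\Lambda(x)=\Lambda_*+o_\ep(1),\qquad\Lambda_*:=\sum_u\lambda_uz_u.
\end{equation}

\smallskip
{\it Step 3: the lower bound.} Fix $\theta>0$. Use the upper choice and $K_x:=-v_xv_x^T$. This shift maps $\me_x$ into itself. Since $\mb$ is bounded, Lemma \ref{root} shows that outside an event of probability $o_\ep(1)$, all states with $s(\rho)\le\ep$ are already more than $\max_uz_u$ below $\sigma^n$. So are the states outside $A$. By \eqref{profile} and Lemma \ref{probe}(ii), every other free state is lowered by at least $z_{u(\rho)}-o(1)$. Thus the shifted matrix has $X_u>z_u-\theta$ for all $u$. By Lemmas \ref{shift} and \ref{probe}(i) and \eqref{cost},
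\begin{equation}\label{lower}
\P\bigl(\me\cap\{X_u>z_u-\theta\text{ for all }u\}\bigr)\ge pe^{-\Lambda_*}-o_\ep(1).
\end{equation}

\smallskip
{\it Step 4: states near the leaders.} Let $J\in\me_x$. If $\rho$ is not free, let $i$ be the first index with $|\rho\cdot\sigma^i|>q$, and put $g(\rho):=H_J(\sigma^i)-H_J(\rho)$. Such a state competes only in the selection of the first $i$ leaders. So a shift that fixes the energies of $\sigma^1,\ldots,\sigma^n$ keeps $J$ in $\me_x$ provided that $g$ stays positive on the non-free states other than the $\pm\sigma^j$, and the free states stay below $\sigma^n$.

Let $\Pi_x$ be the orthogonal projection on the span of $x$. Let $\me_x^*$ be the set of $J\in\me_x$ with
\[
g(\rho)\ge\ep\|\rho-\Pi_x\rho\|^2\quad\text{for all non-free }\rho.
\]
The shift with $K_x=\ep\Pi_x$ lowers each state $\rho$, relative to the $\sigma^j$, by $\ep\|\rho-\Pi_x\rho\|^2$. So it maps $\me_x$ into $\me_x^*$. Also $\ip J{K_x}\le3n\ep$ when $\|J\|\le3$. Lemma \ref{shift}, with $\eta=1$, gives
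\begin{equation}\label{stiff}
\P\Bigl(J\in\bigcup_x(\me_x\setminus\me_x^*)\Bigr)\le3n\ep+o(1).
\end{equation}
Next, there is $c>0$, depending only on $n$ and $q$, such that with high probability, $J\in\me_x$ implies
\begin{equation}\label{angle}
\|\rho-\Pi_x\rho\|\ge c\,d_x(\rho)\quad\text{for all }\rho\in A.
\end{equation}
To see this, let $\tau$ be a nearest point to $\rho$ among the $\pm\sigma^j$. By \eqref{hamming} and the bound on the Gram matrix, $\|\Pi_x(\rho-\tau)\|\le C\|\rho-\tau\|^2$. This proves \eqref{angle} when $d_x(\rho)\le1/(2C)$. In the other case, apply Lemma \ref{geometry}(i) to $\sigma^1,\ldots,\sigma^n,\rho$.

\smallskip
{\it Step 5: the upper bound.} Use the lower choice and $K_x:=v_xv_x^T$. Suppose that $J\in\me_x^*$ and $X_u>z_u+\theta$ for all $u$, and that the above events of high probability occur. By \eqref{profile} and Lemma \ref{probe}(ii), a free state in $A$ is raised by at most $z_{u(\rho)}+o(1)$, so it stays below $\sigma^n$. By \eqref{flat} and Lemma \ref{probe}(ii), a non-free state in $A$ is raised by at most $\ep_N^2d_x(\rho)^2$. For large $N$ this is at most $g(\rho)/2$, by \eqref{angle} and the definition of $\me_x^*$. States outside $A$ stay below $\sigma^n$. So the shifted matrix lies in $\me_x$. By Lemmas \ref{shift} and \ref{probe}(i), \eqref{cost} and \eqref{stiff},
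\begin{equation}\label{upper}
p\ge e^{\Lambda_*}\,\P\bigl(\me\cap\{X_u>z_u+\theta\text{ for all }u\}\bigr)-o_\ep(1).
\end{equation}
Finally, apply \eqref{lower} to the numbers $z_u+\theta$ and \eqref{upper} to the numbers $z_u-\theta$. Letting $N\to\infty$, then $\ep\to0$, and then $\theta\to0$ proves the lemma.
\end{proof}

We have $\Delta_n=\min_uX_u$, and the minimum is attained at $u(\sigma^{n+1})$. The sum of the rates telescopes to $\sum_u\lambda_u=n\gamma(q)$. So by Lemma \ref{clocks}, given the shape and the earlier gaps, $\Delta_n$ and $u(\sigma^{n+1})$ are asymptotically independent, $\Delta_n$ is asymptotically exponential with rate $n\gamma(q)$, and
\begin{equation}\label{attach}
u(\sigma^{n+1})=u\quad\text{with limiting probability}\quad\frac{\lambda_u}{n\gamma(q)}.
\end{equation}

The limit in Theorem \ref{main} follows the same rule. Put $\alpha_l:=\gamma_l/\gamma(q)$. For $0<l<r$, the classes of indices with overlap above $q_l$ are the blocks of the coalescent at time $-\log\alpha_l$. By \cite{bs, pitman}, these nested partitions can be generated from a single block by splitting each block at depth $l$ with an independent Chinese restaurant process of parameters $(\alpha_{l+1},-\alpha_l)$. In other words, let $n_u$ be the number of leaves below a vertex $u$ at depth $l$. Index $n+1$, having reached $u$, moves to its child $u'$ with probability $(n_{u'}-\alpha_{l+1})/(n_u-\alpha_l)$, and starts a new branch with probability $(c_u\alpha_{l+1}-\alpha_l)/(n_u-\alpha_l)$. Multiplying along the path from the root, we see that it branches at $u$ with probability $(c_u\alpha_{l+1}-\alpha_l)/n$. This agrees with \eqref{attach}.

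Since $\Delta_n$ is tight, $\sigma^{n+1}\in A$ with high probability. By Lemma \ref{geometry}(ii), the shape of $G^n$ and the vertex $u(\sigma^{n+1})$ then determine every entry of $G^{n+1}$ up to an error $\max_l(q_{l+1}-q_l)+o(1)$, and they do so in the same way in the limit. The levels were arbitrary, so $(G^{n+1},\Delta_1,\ldots,\Delta_n)$ converges to the claimed law. This completes the induction and the proof of Theorem \ref{main}.\qed

\section{Proofs of Corollary \ref{clusters} and Theorems \ref{valleys} and \ref{chaos}}\label{appsec}
\begin{proof}[Proof of Corollary \ref{clusters}]
Fix $q'\in(q,1)$ and consider the leaders at level $q'$. Since $\sum_n\xi_n/n=\infty$ almost surely, Theorem \ref{main} shows that for large $n$ and small $\theta>0$, the following has probability close to one for large $N$. Every state in $\{H_J\ge M_J-w\}$ has absolute overlap above $q'$ with one of the first $n$ leaders, and no absolute overlap between these leaders is within $\theta$ of $q$.

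Take $\theta<q'-q$, and let $\sigma$ and $\tau$ be attached in this way to leaders $i$ and $j$. By Proposition \ref{ultra},
\[
\min\{|\sigma\cdot\tau|,q'\}=\min\{|\sigma^i\cdot\sigma^j|,q'\}+o(1).
\]
So $|\sigma\cdot\tau|$ is not within $\theta/2$ of $q$, and another use of Proposition \ref{ultra} gives transitivity. On this event, the best states of the classes are the leaders at level $q$ that lie in the window. The limit of their number is the size at time $w$ of a Yule process of rate $\gamma(q)$, which is geometric with mean $e^{\gamma(q)w}$.
\end{proof}

The remaining proofs use a simple observation. If $n$ states have pairwise absolute overlaps at most $1/n$, their Gram matrix has norm at most $2$. Hence
\begin{equation}\label{bessel}
\text{any unit vector has absolute overlap at most $\sqrt{2/n}$ with one of them.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{valleys}]
Let $w_N\to\infty$. For each fixed $n\ge2$, the first $n$ leaders at level $1/n$ are within $w_N$ of the maximum with high probability, by Theorem \ref{main}. Now let $n$ grow slowly with $N$. Conversely, if the stated property holds, then by \eqref{bessel} one of the states has overlap $o(1)$ with the ground state. By Lemma \ref{root}, $w_N$ cannot be bounded along any subsequence.
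\end{proof}

\begin{proof}[Proof of Theorem \ref{chaos}]
We use \eqref{split} with $\eta:=1-e^{-2t_N}$, and regard $J_0$ as the original matrix and $J$ as the perturbed one. Let $\sigma$ and $\tau$ be their respective ground states.

Suppose that $N\eta\to0$. Let $M(c):=M_{J_0+cJ_1}$, so that $\E M(c)=\sqrt{1+c^2}\,\E M(0)$. For $c=b/a$, the maximum $M(c)$ is attained at $\tau$. Testing $M(2c)$ with $\tau$ gives
\[
0\le H_{J_0}(\sigma)-H_{J_0}(\tau)\le M(2c)-2M(c)+M(0),
\]
and the right side has mean $O(c^2N)=o(1)$. On the other hand, apply Lemma \ref{shift} to a single GOE matrix, with the shift $\ep\sigma\sigma^T$ on the event that $\pm\sigma$ are its ground states, as in \eqref{stiff}. This shows that with probability at least $1-3\ep-o(1)$,
\[
H_{J_0}(\sigma)-H_{J_0}(\rho)\ge\ep(1-(\sigma\cdot\rho)^2)\quad\text{for all }\rho.
\]
Since $\ep$ is arbitrary, $|\sigma\cdot\tau|\to1$ in probability.

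Now suppose that $N\eta\to\infty$. Fix $\ep,z>0$ and let $\tilde J:=J+2z\sigma\sigma^T/N$. Since $\sigma$ is determined by $J_0$, the total variation distance between the laws of $(J_0,J)$ and $(J_0,\tilde J)$ is $O(z/\sqrt{N\eta})=o(1)$. If $|\sigma\cdot\tau|\ge2\ep$, then every $\rho$ with $|\sigma\cdot\rho|\le\ep$ satisfies
\[
H_{\tilde J}(\rho)\le H_J(\tau)+z\ep^2\le M_{\tilde J}-3z\ep^2.
\]
Therefore
\[
\P(|\sigma\cdot\tau|\ge2\ep)\le\P\Bigl(\max_{|\sigma\cdot\rho|\le\ep}H_J(\rho)\le M_J-3z\ep^2\Bigr)+o(1).
\]
Take $n\ge\max\{2,2/\ep^2\}$. By \eqref{bessel}, one of the first $n$ leaders of $J$ at level $1/n$ has absolute overlap at most $\ep$ with $\sigma$. So the last probability is at most $\P(\Delta_1+\cdots+\Delta_{n-1}\ge3z\ep^2)$. The gaps are tight by Theorem \ref{main}. Letting $N\to\infty$ and then $z\to\infty$ finishes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{al} P.~M. Aronow and P. Lopatto. Overlap structure of mixed even $p$-spin models. Preprint, arXiv:2609.17442, 2026.

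\bibitem{ac} A. Auffinger and W.-K. Chen. Parisi formula for the ground state energy in the mixed $p$-spin model. {\it Ann. Probab.} 45 (2017), 4617--4631.

\bibitem{biane} P. Biane. Free hypercontractivity. {\it Comm. Math. Phys.} 184 (1997), 457--474.

\bibitem{bs} E. Bolthausen and A.-S. Sznitman. On Ruelle's probability cascades and an abstract cavity method. {\it Comm. Math. Phys.} 197 (1998), 247--276.

\bibitem{bk} A. Bovier and I. Kurkova. Derrida's generalised random energy models 1: models with finitely many hierarchies. {\it Ann. Inst. H. Poincar\'e Probab. Statist.} 40 (2004), 439--480.

\bibitem{chatterjee} S. Chatterjee. Disorder chaos and multiple valleys in spin glasses. Preprint, arXiv:0907.3381, 2009.

\bibitem{cs} S. Chatterjee and L. Sloman. Average Gromov hyperbolicity and the Parisi ansatz. arXiv:1907.03203, 2019.

\bibitem{hbchen} H.-B. Chen. FRSB in the SK spin glass: convergence to full-interval support at zero temperature. Preprint, arXiv:2607.18032, 2026.

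\bibitem{chl} W.-K. Chen, M. Handschy and G. Lerman. On the energy landscape of the mixed even $p$-spin model. {\it Probab. Theory Related Fields} 171 (2018), 53--95.

\bibitem{eldan} R. Eldan. A simple approach to chaos for $p$-spin models. {\it J. Stat. Phys.} 181 (2020), 1266--1276.

\bibitem{fp} S. Franz and G. Parisi. Non trivial overlap distributions at zero temperature. {\it Eur. Phys. J. B} 18 (2000), 485--491.

\bibitem{gg} S. Ghirlanda and F. Guerra. General properties of overlap probability distributions in disordered spin systems. Towards Parisi ultrametricity. {\it J. Phys. A} 31 (1998), 9149--9155.

\bibitem{guerra} F. Guerra. Broken replica symmetry bounds in the mean field spin glass model. {\it Comm. Math. Phys.} 233 (2003), 1--12.

\bibitem{jag} A. Jagannath. Approximate ultrametricity for random measures and applications to spin glasses. {\it Comm. Pure Appl. Math.} 70 (2017), 611--664.

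\bibitem{mprrz} E. Marinari, G. Parisi, F. Ricci-Tersenghi, J. Ruiz-Lorenzo and F. Zuliani. Replica symmetry breaking in short-range spin glasses: theoretical foundations and numerical evidences. {\it J. Stat. Phys.} 98 (2000), 973--1074.

\bibitem{mpv} M. M\'ezard, G. Parisi and M.~A. Virasoro. {\it Spin glass theory and beyond.} World Scientific, 1987.

\bibitem{oai} OpenAI. Full support of the zero-temperature Sherrington--Kirkpatrick order parameter. Preprint, github.com/openai/math, 2026.

\bibitem{pan13} D. Panchenko. The Parisi ultrametricity conjecture. {\it Ann. of Math.} 177 (2013), 383--393.

\bibitem{panbook} D. Panchenko. {\it The Sherrington--Kirkpatrick model.} Springer, 2013.

\bibitem{pitman} J. Pitman. Coalescents with multiple collisions. {\it Ann. Probab.} 27 (1999), 1870--1902.

\bibitem{ruelle} D. Ruelle. A mathematical reformulation of Derrida's REM and GREM. {\it Comm. Math. Phys.} 108 (1987), 225--239.

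\bibitem{sz} E. Subag and O. Zeitouni. The extremal process of critical points of the pure $p$-spin spherical spin glass model. {\it Probab. Theory Related Fields} 168 (2017), 773--820.

\bibitem{talagrand} M. Talagrand. The Parisi formula. {\it Ann. of Math.} 163 (2006), 221--263.

\bibitem{yim} J.-H. Yim. A quantitative tree-likeness bound from average hyperbolicity. Preprint, arXiv:2609.18023, 2026.

\end{thebibliography}

\end{document}
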